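# Stable closed vortices in a three-dimensional Abelian gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Witten's U(1)×U(1) gauge theory on Minkowski space, with a nonnegative quartic potential, has smooth finite-energy stationary solutions in which an Abrikosov–Nielsen–Olesen vortex closes into a ring. They exist for an open set of potentials, for every electromagnetic coupling, every frequency in the mass gap and every large winding number. At zero frequency they are static. Otherwise they carry charge and angular momentum. They are strict local minimizers of the energy at fixed charge, with no symmetry imposed on the competitors, and they are orbitally stable.

## 1. Introduction

### 1.1 Previous results

Benci and Fortunato [1] observed that the vortices of double-well Higgs potentials have infinite energy when extended to $\mathbb R^3$. They looked for finite-energy vortices that behave as particles with a magnetic field and a spin, and found them for the Klein–Gordon–Maxwell system with a potential unbounded below. They later treated nonnegative potentials vanishing at the origin, for small gauge coupling [2]; see also [3]. These solutions are constructed in an axisymmetric class, and their stability is not known. The stability theorems [4, 5] concern non-spinning solitons at small coupling.

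For a double-well potential, the natural finite-energy object is a closed vortex tube, and something must hold it open against its tension. The standard proposal is a persistent current in Witten's model [6]. Static loops ("springs") and spinning loops ("vortons") were predicted by thin-string arguments [7, 8, 9]. Peter [10] argued against springs at physical parameter values.

Radu and Volkov [11] reviewed the existence problem. They reported that thirty years of searches for static loop solitons in Ginzburg–Landau type gauge theories had been negative, and they left rigorous existence as a separate problem. The best results since then that I know of are numerical [12, 13], and their stability simulations switch off the electromagnetic coupling. I know of no previous existence proof for closed vortices in this model, and of no stability proof for a spinning vortex in a three-dimensional theory of Klein–Gordon–Maxwell type. This paper gives both.

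### 1.2 The model

Write $\langle a,b\rangle=\operatorname{Re}\bar ab$ and $\nabla_A=\nabla-iA$. There are two complex scalars $\phi,\sigma$ and two gauge fields $(A^0,A)$, $(B^0,B)$. Put

$$\pi_\phi=(\partial_t-iA^0)\phi,\quad \pi_\sigma=(\partial_t-iB^0)\sigma,\quad E_A=\nabla A^0-\partial_tA,\quad E_B=\nabla B^0-\partial_tB .$$

With $U=(\phi,A,\sigma,B)$, the Lagrangian is $\mathcal E_{\rm kin}-\mathcal E(U)$, where

$$\mathcal E_{\rm kin}=\tfrac12\int|\pi_\phi|^2+|E_A|^2+|\pi_\sigma|^2+g^{-2}|E_B|^2,$$

$$\mathcal E(U)=\int\tfrac12\big(|\nabla_A\phi|^2+|\operatorname{curl}A|^2+|\nabla_B\sigma|^2+g^{-2}|\operatorname{curl}B|^2\big)+V(\phi,\sigma),$$

$$V=\tfrac\lambda8(1-|\phi|^2)^2+\tfrac12(\beta|\phi|^2-\mu)|\sigma|^2+\tfrac\kappa4|\sigma|^4 .$$

All constants are positive, $\beta>\mu$ and $\lambda\kappa>2\mu^2$. Then $V\ge0$, with equality only for $|\phi|=1$, $\sigma=0$. The mass of $\sigma$ is $m=\sqrt{\beta-\mu}$. The pair $(\phi,A)$ is the Abelian Higgs model, and $(\sigma,B)$ is a Klein–Gordon–Maxwell system as in [1].

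Let $\mathcal H=H^1\times H^1\times H^1\times\dot H^1$ over $\mathbb R^3$. A *state* $\mathbf X=(U,\Pi)$ consists of $U\in(1,0,0,0)+\mathcal H$ with $\operatorname{div}B=0$, and $\Pi=(\pi_\phi,E_A,\pi_\sigma,E_B)\in L^2$, satisfying the Gauss laws

$$\operatorname{div}E_A=\langle\pi_\phi,-i\phi\rangle,\qquad \operatorname{div}E_B=g^2\langle\pi_\sigma,-i\sigma\rangle .$$

Its energy is $H=\mathcal E_{\rm kin}+\mathcal E$ and its charge is $Q=\int\langle\pi_\sigma,-i\sigma\rangle$.

Let $\mathcal G$ be the group generated by rigid motions, constant phase rotations of $\sigma$, and gauge transformations $(\phi,A)\mapsto(e^{iq}\phi,A+\nabla q)$ with $q\in H^2$. It acts on states in the natural way.

### 1.3 The result

Let $(\phi_1,A_1)$ be the planar degree-one Abelian Higgs vortex, and set

$$\mu_0=\inf\operatorname{spec}(-\Delta_{\mathbb R^2}+\beta|\phi_1|^2).$$

We have $0<\mu_0<\beta$, because $|\phi_1|<1$ and a planar potential well always binds. The condition $\mu>\mu_0$ is Witten's condition for $\sigma$ to condense in the vortex core. We use cylindrical coordinates $(r,\theta,z)$.

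**Theorem 1.** *Let $\lambda,\beta>0$, $\mu_0<\mu<\beta$, and let $\kappa>\kappa_0(\lambda,\beta,\mu)$. For every $g>0$ and $\omega\in(-m,m)$ there is $N_0$ such that, for every integer $N\ge N_0$, the field equations have a smooth finite-energy solution*

$$\phi=\phi(r,z),\quad A=A_re_r+A_ze_z,\quad A^0=0,\quad \sigma=u(r,z)e^{i(N\theta-\omega t)},\quad B=B_\theta e_\theta,$$

*with $A_r,A_z,B_\theta,B^0$ depending only on $(r,z)$. Let $\mathbf X_N$ be its state at $t=0$, and put $d(\mathbf X)=\inf_{\gamma\in\mathcal G}\|\gamma\mathbf X-\mathbf X_N\|_{\mathcal H\times L^2}$. Then:*

1. *The zero set of $\phi$ is one circle, around which $\phi$ has degree one, and $u>0$ off the axis. As $N\to\infty$, the radius is $(1+o(1))R_N$ and the energy is $(1+o(1))4\pi TR_N$, where $T$ is the tension of the straight string (Section 2) and*
$$R_N=\frac Ng\sqrt{\frac{\pi}{T\log N}} .$$
2. *For $\omega=0$ the solution is static. For $\omega\ne0$ we have $\omega Q>0$, and the angular momentum is $NQ\,e_z$.*
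3. *There are $c_N,\delta_N>0$ such that every state with $d(\mathbf X)<\delta_N$ satisfies*
$$(H-\omega Q)(\mathbf X)\ge(H-\omega Q)(\mathbf X_N)+c_N\,d(\mathbf X)^2 .$$
4. *The solution is orbitally stable. For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. If a solution $\mathbf X(t)$ is continuous in the state space, conserves $H$ and $Q$, and has $d(\mathbf X(0))<\epsilon'$, then $d(\mathbf X(t))<\epsilon$ throughout its interval of existence.*

Large $\kappa$ is used only to verify a nondegeneracy condition (S) on the straight string. The theorem holds whenever (S) does.

The rings are supported mainly by their magnetic field. The proof needs $\log N$ large and gives no explicit $N_0$, so it does not address whether such loops occur at physical sizes. It also makes no claim about the stability of the one-field vortices of [1, 2].

The radius results from the balance between tension and magnetic energy proposed in [7, 8]. The main difficulty is stability. On long wavelengths the magnetic stress cancels the tension to leading order, leaving a margin of relative size $1/\log N$. We bend the core by maps that are nearly isometries. This reduces the margin to the second variation of the self-inductance of a circle, which we compute exactly.

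### 1.4 Elimination of the electric field

As in [1], we first solve the Gauss equation. For $h\in\omega+\dot H^1$ set

$$\mathcal S(U,h)=\mathcal E(U)-\tfrac12\int\big(h^2|\sigma|^2+g^{-2}|\nabla h|^2\big),\qquad F(U)=\max_h\mathcal S(U,h).$$

The maximizer $h_\sigma$ solves $\Delta h=g^2|\sigma|^2h$ and lies between $0$ and $\omega$. By Sobolev's inequality $\mathcal S$ is a continuous polynomial. Hence $h_\sigma$ and $F$ are smooth functions of $U$.

A critical point of $F$ gives a stationary solution with $B^0=h_\sigma-\omega$ and $\Pi=(0,0,-ih_\sigma\sigma,\nabla h_\sigma)$. Testing the Gauss law with $h_\sigma-\omega$ shows that every state satisfies

$$H-\omega Q=F(U)+\tfrac12\Big(\|\pi_\phi\|^2+\|E_A\|^2+\|\pi_\sigma+ih_\sigma\sigma\|^2+g^{-2}\|E_B-\nabla h_\sigma\|^2\Big).\tag{1}$$

Unmarked norms are $L^2$ norms. We shall construct a nondegenerate local minimizer of $F$.

## 2. The straight string

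For $\Psi=(\phi,A,u)$ with $u$ real, in dimension two or three, let

$$\mathcal E_0(\Psi)=\int\tfrac12\big(|\nabla_A\phi|^2+|\operatorname{curl}A|^2+|\nabla u|^2\big)+V(\phi,u).$$

For a perturbation $\psi=(\eta,a,\xi)$ put $G_\Psi\psi=\operatorname{div}a-\langle i\phi,\eta\rangle$ and $\mathbb D\psi=(\nabla_A\eta,\nabla a,\nabla\xi)$. We use the gauge-fixed Hessian, as in [14]. Integration by parts gives

$$\mathcal Q_\Psi(\psi):=\mathcal E_0''(\Psi)[\psi]+\|G_\Psi\psi\|^2=\int|\mathbb D\psi|^2+\mathcal V_\Psi(\psi),$$

$$\mathcal V_\Psi(\psi)=|\phi|^2|a|^2+\langle i\phi,\eta\rangle^2-4a\cdot\langle\nabla_A\phi,i\eta\rangle+V''(\phi,u)[(\eta,\xi)] .$$

In the vacuum, $\mathcal V=|a|^2+\langle i\phi,\eta\rangle^2+\lambda\langle\phi,\eta\rangle^2+m^2\xi^2$.

**Condition (S).** On $\mathbb R^2$, $\mathcal E_0$ has a smooth critical point

$$\Psi_0=(\phi_0,A_0,u_0)=\big(f_0(|y|)e^{i\arg y},\ \alpha_0(|y|)\nabla\arg y,\ u_0(|y|)\big)$$

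with $f_0>0$ on $(0,\infty)$, $f_0'(0)>0$ and $u_0>0$. The functions $1-f_0$, $1-\alpha_0$, $u_0$ decay exponentially with their derivatives. The form $\mathcal Q_{\Psi_0}$ is nonnegative, and its kernel is spanned by the translation modes

$$\big((\nabla_{A_0}\phi_0)_j,\ \partial_jA_0-\nabla(A_0)_j,\ \partial_ju_0\big),\qquad j=1,2 .$$

We set $T=\mathcal E_0(\Psi_0)>0$.

**Proposition 2.** *If $\mu_0<\mu<\beta$, then (S) holds for all large $\kappa$.*

*Proof.* We use the theorem of Gustafson and Sigal [14, Theorem 1]. For every $\lambda>0$, the gauge-fixed Abelian Higgs Hessian at $(\phi_1,A_1)$ annihilates the two translation modes and is bounded below by a positive constant on their orthogonal complement.

Since $\mu_0<\mu<\beta$, the functional $\int|\nabla v|^2+(\beta|\phi_1|^2-\mu)v^2+\frac12v^4$ has a positive radial minimizer $v_1\in H^1(\mathbb R^2)$. The operator $-\Delta+\beta|\phi_1|^2-\mu+v_1^2$ has ground state $v_1$, with isolated eigenvalue $0$. Adding $2v_1^2$ makes it strictly positive.

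Write $u=\kappa^{-1/2}v$. The equation for $v$ no longer contains $\kappa$, and the equation for $\phi$ contains $v$ only through $\kappa^{-1}\beta v^2\phi$. At $\kappa^{-1}=0$ we have the solution $(\phi_1,A_1,v_1)$.

Consider perturbations with the symmetry in (S). The gauge-fixing term vanishes on them, and they are orthogonal to the translation modes. The linearization $H^2\to L^2$ is therefore triangular with invertible diagonal blocks. The implicit function theorem gives solutions $(\phi_0,A_0,v_0)$ converging to $(\phi_1,A_1,v_1)$ in $H^2$, and in $C^1$ by elliptic estimates. This gives the stated positivity of $f_0$ and $f_0'(0)$.

The operator $-\Delta+\beta|\phi_0|^2-\mu+v_0^2$ has exactly one eigenvalue near zero, its lowest. So $v_0$ is its ground state and is positive.

In $\mathcal Q_{\Psi_0}$ the coupling between $(\eta,a)$ and $\xi$ is $O(\kappa^{-1/2})$. The limiting direct sum is nonnegative, with a two-dimensional kernel and a spectral gap. Thus, for large $\kappa$, $\mathcal Q_{\Psi_0}$ has exactly two eigenvalues below a fixed positive number. The translation modes are exact null vectors and account for both.

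These modes decay exponentially, being eigenfunctions below the essential spectrum. Radial integration and elliptic estimates give the decay of the profiles. ∎

From now on we assume (S). Fix an odd $\nu\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ with $\int\partial_iu_0\,\nu_j=\delta_{ij}$, and put $P\xi=\int\xi\nu\,dy$. Since $P$ is injective on the kernel and the essential spectrum is positive,

$$\mathcal Q_{\Psi_0}(\psi)+t|P\xi|^2\ge ct\|\psi\|_{H^1(\mathbb R^2)}^2\qquad(0<t\le1).\tag{2}$$

## 3. Approximate rings

Put $L=\log N$ and $D=L^2$. For $p=(R,z_0)$ with $R_N/2\le R\le2R_N$, let $y=(r-R,z-z_0)$. Thus $|y|$ is the distance to a circle of radius $R$.

Constants $c,C>0$ are independent of $N$ and $p$, and $o(1)$ refers to $N\to\infty$. We have $\log R\sim L$, $N/R\asymp\sqrt L$ and $e^{-cD}=O(R^{-\infty})$. Integrating first over coaxial circles gives

$$\int e^{-c|y|}dx\le CR,\qquad\int\frac{e^{-c|y'|}}{|x-x'|}dx'\le CL,\qquad\int\frac{e^{-c|y'|}}{|x-x'|^2}dx'\le\frac C{1+|y|}.\tag{3}$$

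Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $z_0=0$ define

$$\vartheta=\arg\big(|x|^2-R^2+2iRz\,\chi(|x|/2R)\big).$$

On $|y|\le R/2$ we have $\vartheta=\arg y+\arg(r+R-iz)$, and $\vartheta=0$ for $|x|\ge4R$. With $\chi_D=\chi(2|y|/D)$, define $\Psi_p=(\phi_p,A_p,u_p)$ by

$$\phi_p=\big(1-\chi_D(1-f_0)\big)e^{i\vartheta},\qquad A_p=\nabla\vartheta-\chi_D(1-\alpha_0)\nabla\arg y,\qquad u_p=\chi_Du_0 .$$

For other $z_0$, translate vertically.

These fields depend smoothly on $(x,p)$ and are uniformly bounded with their derivatives. They are a vacuum on $|y|\ge D$, and $\Psi_p-\Psi_0(y)\to0$ in $C^1(|y|\le2D)$. Curvature and cutoff errors tend to zero, so

$$\mathcal E_0(\Psi_p)=2\pi TR+o(R),\qquad|\mathcal E_0'(\Psi_p)|\le o(1)e^{-c|y|}\ \text{ pointwise}.\tag{4}$$

Since $|\omega|<m$, we also have

$$\mathcal V_{\Psi_p}(\psi)-\omega^2\xi^2\ge(c-Ce^{-c|y|})|\psi|^2.\tag{5}$$

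For a function $\xi$ on $\mathbb R^3$, we compute $P\xi(\theta)$ in the half-plane of angle $\theta$, using the coordinate $y$.

**Lemma 3.** *For each $t\in(0,1]$ there is $c_t>0$ such that, for large $N$ and all $\psi\in H^1(\mathbb R^3)$,*

$$\mathcal Q_{\Psi_p}(\psi)-\tfrac12\|r^{-1}\partial_\theta\xi\|^2-\omega^2\!\int_{|y|>D}\xi^2+tR\int_0^{2\pi}|P\xi|^2d\theta\ \ge\ c_t\|\psi\|_{H^1}^2 .$$

*Proof.* Suppose first that $\psi$ is supported in $|y|\le D$. There $dx=(1+o(1))R\,d\theta\,dy$. Up to an error $o(1)\|\psi\|_{H^1}^2$, the form $\mathcal Q_{\Psi_p}(\psi)$ equals

$$\|r^{-1}\partial_\theta\psi\|^2+R\int_0^{2\pi}\Big[\mathcal Q_{\Psi_0}\big(\eta,(a_r,a_z),\xi\big)+\int\big(|\nabla_ya_\theta|^2+f_0^2a_\theta^2\big)dy\Big]d\theta ,$$

where $\partial_\theta$ acts on Cartesian components. The form in $a_\theta$ is coercive, and (2) handles the rest.

If $\psi$ is supported in $|y|\ge D/2$, the claim follows from (5). A quadratic partition of unity combines the two cases with an error $O(D^{-2})\|\psi\|^2$. ∎

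## 4. Existence

Call $U$ *symmetric* if it has the form in Theorem 1 at $t=0$, with $u$ real. For such $U$ write

$$\Psi=(\phi,A,u),\qquad h=h_\sigma,\qquad w=\frac Nr-B_\theta,\qquad J=u^2w\,e_\theta,\qquad I=\iint u^2w\,dr\,dz .$$

Here $J$ is the electric current density and $I$ the total current. We have $F=\mathcal E_0(\Psi)+\mathcal M-\mathcal K$, with

$$\mathcal M=\tfrac12\int u^2w^2+g^{-2}|\nabla B|^2,\qquad\mathcal K=\tfrac12\int u^2h^2+g^{-2}|\nabla h|^2 .$$

**Proposition 4.** *For large $N$, $F$ has a smooth symmetric critical point $U$ with $u>0$ off the axis and $F(U)\sim4\pi TR_N$. For some $p=(R,0)$ with $R\sim R_N$, it satisfies*

$$\|\Psi-\Psi_p\|_\infty+\|\nabla(\phi-\phi_p)\|_\infty\to0,\tag{6}$$

$$\big|1-|\phi|\big|+|\nabla_A\phi|+|\operatorname{curl}A|+u+|\nabla_B\sigma|\le Ce^{-c_0|y|},\tag{7}$$

$$I\asymp L^{-1/2},\quad|J|\le CL^{-1/2}e^{-c|y|},\quad\|\nabla B\|^2\le CR,\quad|\nabla h|\le\frac C{L(1+|y|)},\tag{8}$$

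$$0\le w\le CL^{-1/2}\log(2+|y|),\quad|h|\le CL^{-1}\log(2+|y|)\qquad(|y|\le R/2).\tag{9}$$

*For fixed $N$, the fields $\phi-1,A,\sigma$ decay exponentially with all derivatives, and $\nabla^jB=O(|x|^{-2-j})$.*

*Proof.* Fix a small $\delta>0$. In particular, require $2\delta<u_0$ on the unit disc and on $\operatorname{supp}\nu$. We minimize

$$\mathfrak F(U,p)=F(U)+\tfrac12\|G_{\Psi_p}\psi\|^2+\pi R_N|P\xi|^2,\qquad\psi=(\eta,a,\xi)=\Psi-\Psi_p,$$

over symmetric $U$ and $p=(R,z_0)$, subject to $R_N/2\le R\le2R_N$ and $\|\psi\|_\infty\le\delta$.

**Step 1: energy bounds.** Let $\chi_*$ equal $1$ for $|y|\le D$ and $0$ for $|y|\ge R/2$, and be affine in $\log|y|$ in between. Then

$$\int|\nabla\chi_*|^2\le \frac{CR}L,\qquad\int\frac{|\nabla\chi_*|^2}{r^2}\sim\frac{4\pi^2}{RL}.$$

The choice $R=R_N$, $\psi=0$, $B=N\chi_*\nabla\theta$ has $uw=0$. It gives

$$\inf\mathfrak F\le(1+o(1))4\pi TR_N.\tag{10}$$

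The trial function $h=\omega(1-\chi_*)$ gives, for every admissible $U$,

$$\mathcal K\le\tfrac12\omega^2\int_{|y|>D}\xi^2+CR/L.\tag{11}$$

Expand $\mathcal E_0(\Psi_p+\psi)$ to second order. The remainder density is $-a\cdot\langle\nabla_{A_p}\eta,i\eta\rangle$ plus terms of degree three and four in $\psi$ with bounded coefficients. Its integral is $O(\delta)\|\psi\|_{H^1}^2$. So (4), (11) and Lemma 3 yield, for small $\delta$,

$$\mathfrak F\ge2\pi TR+\mathcal M+c\|\psi\|_{H^1}^2-o(R).\tag{12}$$

Suppose that $\mathcal M\le CR$, and let $\bar B(s)$ be the mean of $B_\theta$ on the planar circle $|y|=s$. The integrals of $w^2$ and $|\nabla B_\theta|^2$ over the unit disc are bounded, so $\bar B(1)=N/R+O(1)$. From $\int B_\theta^2/r^2\,dx\le CR$ we get $\bar B(s_1)=O(1)$ for some $s_1\in(R/4,R/2)$. By Cauchy–Schwarz,

$$\Big(\frac NR+O(1)\Big)^2\le\int_1^{s_1}|\bar B'|^2s(R-s)\,ds\int_1^{s_1}\frac{ds}{s(R-s)}\le\frac{\|\nabla B\|^2}{4\pi^2}\,\frac{\log R}R .$$

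Since $N/R\to\infty$, this gives

$$\mathcal M\ge(1-o(1))\frac{2\pi^2N^2}{g^2RL}=(1-o(1))\,2\pi T\frac{R_N^2}R.\tag{13}$$

**Step 2: a minimizer.** By translation we may take $z_0=0$. Minimizing sequences are bounded by (12), and the constraints are weakly closed.

The functional $F$ is the supremum of $\mathcal S(\cdot,h)$ over $h\in\omega+C_c^\infty$. Each of these is weakly lower semicontinuous on the admissible set, because $V-\frac12h^2u^2\ge0$ outside a fixed compact set. Hence a minimizer exists. Replacing $u$ by $|u|$, we may assume $u\ge0$. By (10), (12) and (13),

$$R\sim R_N,\qquad\|\psi\|_{H^1}^2=o(R),\qquad\mathcal M\asymp R,\qquad\mathfrak F\sim4\pi TR_N .$$

**Step 3: the magnetic field.** The field $B$ is the unique minimizer of $\mathcal M$ for the given $u$. In terms of $rB_\theta$,

$$2\mathcal M=\int r^{-2}\big(u^2(N-rB_\theta)^2+g^{-2}|\nabla(rB_\theta)|^2\big).$$

Truncation gives $0\le rB_\theta\le N$, that is, $0\le w\le N/r$. The Euler–Lagrange equation is $-\Delta B=g^2J$. Off the axis it reads $\Delta w=(g^2u^2+r^{-2})w$.

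Testing with $B$ gives $2\mathcal M=2\pi NI$, so $I\asymp L^{-1/2}$. Harnack's inequality now gives $w\le CL^{-1/2}$ on $|y|\le1$.

On $1\le|y|\le R/2$, the function $\int_1^{|y|}e^{-2s/R}\,ds/s$ is superharmonic and comparable to $\log|y|$. The function $w$ is subharmonic, and $w\le C\sqrt L$ on $|y|=R/2$. Comparison proves the bound on $w$ in (9).

**Step 4: the pointwise constraint is inactive.** For axisymmetric $0\le\varrho\in C_c^\infty$ and small $t>0$, the perturbation $(1-t\varrho)\psi$ is admissible. Thus the derivative of $\mathfrak F$ in the direction $\varrho\psi$ is nonpositive. Its quadratic part is

$$\int\tfrac12\nabla\varrho\cdot\nabla|\psi|^2+\varrho\big(|\mathbb D\psi|^2+\mathcal V_{\Psi_p}(\psi)\big).$$

The other contributions are as follows.

- The Taylor remainder contributes $O(\delta)\int\varrho(|\mathbb D\psi|^2+|\psi|^2)$. No derivative of $\varrho$ occurs, because $\langle\eta,i\eta\rangle=0$.
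- The residual in (4) and the term $\pi R_N|P\xi|^2$ contribute $O(1)\int\varrho e^{-c|y|}$.
- The term $\mathcal M-\mathcal K$ contributes $\int\varrho(w^2-h^2)(u_p+\xi)\xi\ge-\int\varrho(\omega^2\xi^2+Ce^{-c|y|})$, by Step 3.

With (5) and $|\psi|\le\delta$, we obtain in distributions

$$-\Delta|\psi|^2+c|\psi|^2\le Ce^{-c|y|}.\tag{14}$$

Convolution with the Yukawa kernel gives $|\psi|\le Ce^{-c|y|}$, with a smaller $c$.

Fix $K$. By axisymmetry and $\|\psi\|^2=o(R)$, the integral of $|\psi|^2$ over a unit ball centred in $\{|y|\le K\}$ is $o(1)$. The mean value inequality on a ball of radius $s<1$ gives $|\psi|^2\le o(1)s^{-3}+Cs^2$ at its centre. Thus $\psi\to0$ uniformly on $|y|\le K$.

On $|y|\ge K$, (14) and the maximum principle give $|\psi|^2\le o(1)+Ce^{-cK}$. Since $K$ is arbitrary, $\|\psi\|_\infty\to0$.

**Step 5: the added terms vanish.** An axisymmetric gauge variation changes only the term containing $G=G_{\Psi_p}\psi$. Hence $(-\Delta+\langle\phi_p,\phi\rangle)G=0$. The operator $-\Delta+|\phi_p|^2$ is uniformly positive, by the slicing argument of Lemma 3. Since $\|\psi\|_\infty\to0$, it follows that $G=0$.

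Now vary $p$ with $U$ fixed. The gauge term has zero derivative because $G=0$. Also $P\xi=\int u(p+y)\nu(y)\,dy$, whose derivative in $p$ is $\mathrm{Id}+o(1)$. Stationarity forces $P\xi=0$.

Thus $F'(U)$ vanishes on bounded symmetric directions, and by density on all symmetric directions. Symmetric configurations are the fixed points of a compact group preserving $F$. This group is generated by axial rotations combined with phase rotations of $\sigma$, and by the reflection $\theta\mapsto-\theta$ combined with $(\sigma,B)\mapsto(\bar\sigma,-B)$. Averaging over it gives $F'(U)=0$.

**Step 6: the remaining estimates.** The equations are elliptic in the gauge $G=0$, $\operatorname{div}B=0$. So $U$ is smooth, and $u>0$ off the axis by the strong maximum principle.

The equations for $(\eta,a)$ give

$$|\Delta(\eta,a)|\le C\big(|\psi|+|\nabla(\eta,a)|+|\mathcal E_0'(\Psi_p)|\big).$$

Local estimates prove (6), and all of (7) except the bound on $\nabla_B\sigma$.

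On $|y|\le R/4$, that bound follows from $\Delta u=(w^2+O(1))u$ and Step 3. Elsewhere, $|J|\le Nu^2/r$ and $B=g^2(-\Delta)^{-1}J$ give $|B|\le R^C$. Local estimates for $\sigma$ then give $|\nabla_B\sigma|\le R^Ce^{-c|y|}$, which suffices when $|y|\ge R/4$. The bound on $J$ follows.

By (11) and the decay of $\xi$, we have $\omega\int hu^2=2\mathcal K\le CR/L$. For $\omega\neq0$, apply the Harnack and comparison argument of Step 3 to $h/\omega\in[0,1]$. This proves the bound on $h$ in (9). For $\omega=0$ we have $h=0$. The bound on $\nabla h$ follows from $\Delta h=g^2u^2h$ and (3).

Elliptic estimates and $\int J=0$ give the decay statements for fixed $N$. ∎

## 5. The self-inductance of a bent circle

Let $\Gamma(\theta)=e_r$ be the unit circle. For $\ell\ge2$ and $\alpha_1^2+\alpha_2^2=1$, consider

$$f=\alpha_1\big(\cos(\ell\theta+\theta_1)\,e_r-\ell^{-1}\sin(\ell\theta+\theta_1)\,e_\theta\big)+\alpha_2\cos(\ell\theta+\theta_2)\,e_z.\tag{15}$$

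Then $f'\cdot e_\theta=0$. Let $\varkappa$ be the mean of $|f'|^2$, and let $j$ be the mean-zero primitive of $\varkappa-|f'|^2$. Put

$$\tilde f=-\varkappa e_r+je_\theta,\qquad\Gamma_t=\Gamma+tf+\tfrac12t^2\tilde f .$$

Then $|\Gamma_t'|=1+O(t^3)$. Moreover $|f^{(i)}|\le C\ell^i$ for $i\le2$, $|\tilde f|+|\tilde f'|\le C\ell^2$, and $|\tilde f''|\le C\ell^3$.

Define $S_0=0$ and $S_n=4\sum_{i=1}^n(2i-1)^{-1}$. These sums are familiar from the vibration theory of thin rings.

**Lemma 5.** *We have*

$$\iint\partial_t^2\Big|_{t=0}\frac{\Gamma_t'(\theta)\cdot\Gamma_t'(\tilde\theta)}{|\Gamma_t(\theta)-\Gamma_t(\tilde\theta)|}\,d\theta\,d\tilde\theta=-2\pi(\alpha_1^2n_1+\alpha_2^2n_2),$$

*where*

$$8n_1=(4\ell^2-1)S_\ell-4\ell^2-8,\qquad8n_2=(4\ell^2-3)S_\ell-4\ell^2 .$$

*In particular $n_1,n_2\ge\frac38(\ell^2-1)S_\ell\ge c\ell^2\log\ell$.*

*Proof.* The integrand is bounded, since $|\Gamma_t'|=1+O(t^3)$. In this proof put $x=\theta-\tilde\theta\in(0,2\pi)$ and $d=2\sin(x/2)$, and let $\Delta$ denote the difference of values at $\theta$ and $\tilde\theta$. The part of the integrand quadratic in $f$ is

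$$\frac{2f'(\theta)\cdot f'(\tilde\theta)}d-2\big(\Gamma'(\theta)\cdot f'(\tilde\theta)+f'(\theta)\cdot\Gamma'(\tilde\theta)\big)\frac{\Delta\Gamma\cdot\Delta f}{d^3}+\cos x\Big(\frac{3(\Delta\Gamma\cdot\Delta f)^2}{d^5}-\frac{|\Delta f|^2}{d^3}\Big).$$

Average over $\theta$ with $x$ fixed. In the term linear in $\tilde f$, only the dilation $-\varkappa e_r$ survives, and it contributes $-\varkappa\cos x/d$. There are no mixed terms in $\alpha_1,\alpha_2$. So the average is $(\alpha_1^2p_1+\alpha_2^2p_2)/d$, and we may take $\theta_1=\theta_2=0$ to compute $p_1,p_2$.

We use the cosine polynomials

$$\mathsf F=\frac{\sin^2(\ell x/2)}{\sin^2(x/2)}=\sum_{|n|<\ell}(\ell-|n|)\cos nx,\qquad\mathsf D=\cot\tfrac x2\,\sin\ell x=\cos\ell x+\sum_{|n|<\ell}\cos nx .$$

The vertical displacement gives directly

$$p_2=\ell^2\cos\ell x-\tfrac12\ell^2\cos x-\tfrac12\mathsf F+\tfrac12(1-\cos\ell x).$$

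For the planar displacement, $f'=-\ell_*\sin\ell\theta\,e_r$ with $\ell_*=\ell-\ell^{-1}$. In the frame at the midpoint angle $\bar\theta$,

$$\Delta\Gamma=d\,e_\theta,\qquad \Delta f=2a_1\cos\ell\bar\theta\,e_\theta+2a_2\sin\ell\bar\theta\,e_r,$$

$$a_1=\sin\tfrac x2\cos\tfrac{\ell x}2-\ell^{-1}\cos\tfrac x2\sin\tfrac{\ell x}2,\qquad a_2=\ell^{-1}\sin\tfrac x2\cos\tfrac{\ell x}2-\cos\tfrac x2\sin\tfrac{\ell x}2 .$$

Therefore

$$\begin{aligned}p_1&=\ell_*^2\cos x\,(\cos\ell x-\tfrac12)+4\ell_*a_1\cos\tfrac x2\sin\tfrac{\ell x}2+\cos x\,\frac{4a_1^2-2a_2^2}{d^2}\\
&=\ell_*^2\cos x\,(\cos\ell x-\tfrac12)+\ell_*\big[\sin x\sin\ell x-\ell^{-1}(1+\cos x)(1-\cos\ell x)\big]\\
&\quad+\big(\tfrac12-\tfrac1{4\ell^2}\big)\cos x\,(1+\cos\ell x)+\big(\ell^{-2}-\tfrac12\big)\big[\mathsf F-\tfrac12(2+\cos x)(1-\cos\ell x)\big]\\
&\quad-\tfrac1{2\ell}(\mathsf D-\sin x\sin\ell x).\end{aligned}$$

Both $p_i$ vanish at $x=0$. The identity $\sin^2ns/\sin s=\sum_{i=1}^n\sin(2i-1)s$ gives $\int_0^{2\pi}(1-\cos nx)\,dx/d=S_n$. Hence $n_i=\mathsf S[p_i]$, where $\mathsf S$ is the linear functional with $\mathsf S[\cos nx]=S_n$.

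With $\iota=4/(4\ell^2-1)$, summation gives

$$\mathsf S[\cos x]=4,\qquad\mathsf S[\cos x\cos\ell x]=S_\ell-\iota,\qquad\mathsf S[\sin x\sin\ell x]=-2\ell\iota,$$

$$\mathsf S[\mathsf D]=2\ell S_\ell-4\ell,\qquad\mathsf S[\mathsf F]=(\ell^2-\tfrac14)S_\ell-3\ell^2 .$$

Substitution gives the formula for $n_2$, and

$$n_1=\big(\tfrac{\ell^2}2-\tfrac18\big)S_\ell-\tfrac{\ell^2}2+2-\ell^{-2}-\big(3\ell^2-\tfrac74+\tfrac1{4\ell^2}\big)\iota .$$

The last product equals $3-\ell^{-2}$, which gives the formula for $n_1$. The lower bounds follow from $S_\ell\ge4$. ∎

Both formulas vanish at $\ell=1$, as invariance under rigid motions requires.

## 6. The Hessian without symmetry

Let $U$ be the solution of Proposition 4. We write a perturbation as

$$W=(\eta,a,s,b),\qquad s=e^{iN\theta}(\xi+i\zeta),\qquad\psi=(\eta,a,\xi),\qquad Z=u\nabla(\zeta/u)-ub .$$

Let $\Sigma\subset\mathcal H$ be the gauge slice $\{\operatorname{div}b=0,\ G_\Psi\psi=0\}$. The gauge directions $(iq\phi,\nabla q,0,0)$ lie in the kernel of $F''=F''(U)$. The operator $-\Delta+|\phi|^2:H^2\to L^2$ is invertible. So any $W$ with $\operatorname{div}b=0$ can be moved into $\Sigma$ by adding a gauge direction, without changing $s$ or $b$.

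The *six generators* are the infinitesimal translations, the rotations about the two horizontal axes, and the phase rotation of $\sigma$, applied to $U$ and moved into $\Sigma$.

**Proposition 6.** *For large $N$, $F''\ge0$ on $\Sigma$, and its kernel there is spanned by the six generators.*

We say that $W$ has *mode* $\ell$ if $\eta,\xi,\zeta$ and the cylindrical components of $a,b$ are combinations of $\cos\ell\theta$ and $\sin\ell\theta$. Different modes are $F''$-orthogonal by symmetry, so we treat each separately.

### 6.1 Coercivity away from displacements

Keep $h$ fixed at its value for the solution. Let $\Lambda$ be $\mathcal S(\cdot,h)$ with the term $\frac1{2g^2}\|\operatorname{curl}B\|^2$ omitted, and let $\mathcal B$ be the Hessian of $\Lambda$ at $U$. The field equations say that $\Lambda'[W]=-\int J\cdot b$. Since $F\ge\mathcal S(\cdot,h)$ with equality at $U$,

$$F''[W]\ge\mathcal B(W)+g^{-2}\|\operatorname{curl}b\|^2.\tag{16}$$

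With $c_0$ from (7), define

$$\|b\|_*^2=\int e^{-c_0|y|}|b|^2,\qquad n(W)^2=\|(\eta,a)\|_{H^1}^2+\|s\|^2+\|\nabla_Bs\|^2+\|b\|_*^2,$$

$$[\![W]\!]^2=\int_{|y|<D}\big(|\psi|^2+|\nabla\psi|^2+|Z|^2\big)+R^{-10}n(W)^2 .$$

By the Hölder and Sobolev inequalities, $\|b\|_*^2\le CR^{2/3}\|\nabla b\|^2$.

**Lemma 7.** *Let $W\in\mathcal H$ have mode $\ell$ and satisfy $G_\Psi\psi=0$. If $\ell=0$, assume also $\zeta=0$. If $P\xi\equiv0$, then for large $N$, uniformly in $\ell$,*

$$\mathcal B(W)+R^{-8}\|b\|_*^2\ge c[\![W]\!]^2 .$$

*For fixed $k_0>0$, the same holds for $\ell\ge k_0R$ without the condition on $P\xi$. In that case $c$ and the threshold for $N$ depend on $k_0$.*

*Proof.* For a small fixed $\tau>0$, let

$$\alpha=\frac\pi2\,\frac{\sinh\tau(|y|-D)}{\sinh\tau D}\qquad(D\le|y|\le2D),$$

extended by $0$ inside and by $\pi/2$ outside. Then $|\nabla\alpha|^2\le C\tau^2\sin^2\alpha+O(R^{-\infty})$.

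Put $W_1=W\cos\alpha$, $W_2=W\sin\alpha$, and $\mathcal B^+(W)=\mathcal B(W)+\|G_\Psi\psi\|^2$. The IMS localization formula gives

$$\mathcal B(W)=\mathcal B^+(W_1)+\mathcal B^+(W_2)-\int|\nabla\alpha|^2\big(|\eta|^2+|a|^2+|s|^2\big).$$

*Outer part.* By (7) and $|h|\le|\omega|<m$,

$$\mathcal B^+(W_2)\ge c\,\mathcal P_2-O(R^{-\infty})\|b\|_*^2,\qquad\mathcal P_2=\|(\eta_2,a_2)\|_{H^1}^2+\|s_2\|^2+\|\nabla_Bs_2\|^2 .$$

For small $\tau$, this absorbs the localization error up to $O(R^{-\infty})n(W)^2$.

*Inner part.* The function $u$ solves $-\Delta u+\Upsilon u=0$, where $\Upsilon=w^2-h^2+\beta|\phi|^2-\mu+\kappa u^2$. Hence

$$\int|\nabla\zeta_1|^2+\Upsilon\zeta_1^2=\int u^2|\nabla(\zeta_1/u)|^2.\tag{17}$$

Expand the Hessian, integrate once by parts in $\theta$, and use (17). The result is the identity

$$\mathcal B^+(W_1)=\mathcal Q_\Psi(\psi_1)+\int(w^2-h^2)\xi_1^2+|Z_1|^2+4w\xi_1\,Z_1\cdot e_\theta ,$$

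where $Z_1$ is formed from $W_1$.

By (9), $w$ and $h$ are $o(1)$ on $|y|\le2D$. By (6), $\mathcal Q_\Psi$ differs from $\mathcal Q_{\Psi_p}$ by $o(1)\|\cdot\|_{H^1}^2$. If $P\xi=0$, apply Lemma 3 with $t=1$. If $\ell\ge k_0R$, apply it with $t=t(k_0)$ so small that $tR\int|P\xi|^2d\theta\le\frac12\|r^{-1}\partial_\theta\xi_1\|^2$. In both cases,

$$\mathcal B(W)\ge c\,\mathcal P-O(R^{-\infty})n(W)^2,\qquad\mathcal P=\|\psi_1\|_{H^1}^2+\|Z_1\|^2+\mathcal P_2 .$$

It remains to control $\zeta_1$. For $\ell\ne0$, the $\theta$-component of $Z_1$ gives $\|\zeta_1\|\le CR(\|Z_1\|+\|b\|_*)$. By (17), the same bound holds for $\|\nabla\zeta_1\|$. For $\ell=0$ we have $\zeta_1=0$. Thus $n(W)^2\le CR^2(\mathcal P+\|b\|_*^2)$, and the lemma follows. ∎

By (16), $F''[W]>0$ for every nonzero $W\in\Sigma$ covered by Lemma 7.

### 6.2 A transport inequality

Let $\Phi_t=\mathrm{id}+tX+\frac12t^2Y$, where $X,Y\in C_c^\infty$ satisfy $|\nabla X|+|\nabla Y|\le C$ and $X$ has mode $\ell$. Let $\mathfrak g_t=(d\Phi_t)^{\mathsf T}d\Phi_t$. Dots denote $t$-derivatives at $0$.

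Push $\phi,\sigma,h$ forward as functions and $A$ as a one-form. Push $J$ forward as a divergence-free current:

$$J_t\circ\Phi_t=\frac{d\Phi_t\,J}{\det d\Phi_t}.$$

We do not transport $B$. Instead we set

$$B_t=g^2(-\Delta)^{-1}J_t,\qquad\mathcal N_t=\iint\frac{J_t(x)\cdot J_t(x')}{4\pi|x-x'|}\,dx\,dx',\qquad\tilde b=\partial_t|_0\,\Phi_t^*B_t .$$

Let $W_X\in\mathcal H$ be the velocity of this curve of configurations. It has mode $\ell$, its $b$-component is divergence-free, and its $\xi$-component is $-X\cdot\nabla u$.

The field $\tilde b$ also has mode $\ell$. Changing variables in the Newton potential and using (3) gives $|\tilde b|\le CL$. We also have

$$\int J\cdot\Phi_t^*B_t=\int J_t\cdot B_t=g^2\mathcal N_t.\tag{18}$$

Let $\Lambda_t$ be $\Lambda$ computed in the metric $\mathfrak g_t$, with $A,B$ regarded as one-forms. Write $\ddot\Lambda=\partial_t^2|_0\Lambda_t(U)$ and $\dot\Lambda'[W]=\partial_t|_0\Lambda_t'(U)[W]$.

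**Lemma 8.** *Let $W\in\Sigma$ have mode $\ell$, with $P\xi=0$, and with $\zeta=0$ if $\ell=0$. Put $\hat W=W+(0,0,0,\tilde b)$. Then*

$$F''[W_X+W]\ge c\big([\![\hat W]\!]^2+\|\nabla b\|^2\big)-\tfrac12g^2\ddot{\mathcal N}+\ddot\Lambda+2\dot\Lambda'[\hat W]-R^{-6}.\tag{19}$$

*If $|\dot{\mathfrak g}|\le\epsilon(1+|y|)$, then $|\dot\Lambda'[\hat W]|\le C\epsilon\sqrt R\,[\![\hat W]\!]$.*

*Proof.* Add $t$ times the push-forward of $W$ to the curve above, and call the result $U_t$. Since $F'(U)=0$,

$$F(U_t)=F(U)+\tfrac12t^2F''[W_X+W]+o(t^2).$$

Also $F(U_t)\ge\mathcal S(U_t,h\circ\Phi_t^{-1})$, with equality at $t=0$. After a change of variables, the right side equals

$$\Lambda_t\big(\phi+t\eta,\,A+ta,\,\sigma+ts,\,\Phi_t^*B_t+tb\big)+\tfrac12g^2\mathcal N_t+t\int J\cdot b+\frac{t^2}{2g^2}\|\nabla b\|^2+o(t^2).$$

By (18) and $\Lambda'[W]=-\int J\cdot b$, the second derivative of the first term is

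$$\mathcal B(\hat W)-g^2\ddot{\mathcal N}+\ddot\Lambda+2\dot\Lambda'[\hat W].$$

Apply Lemma 7 to $\hat W$. Since $R^{-8}\|b+\tilde b\|_*^2\le o(1)\|\nabla b\|^2+R^{-6}$, we obtain (19).

For the last claim, $\dot\Lambda'[\hat W]$ is the integral of $\dot{\mathfrak g}$ against the first variation of the stress tensor of $\Lambda$. The function $h$ is not varied. The variation of the tensor $\langle(\nabla_B\sigma)_i,(\nabla_B\sigma)_j\rangle$ is twice the symmetric part of

$$\nabla u\otimes\nabla\xi+uw^2\xi\,e_\theta\otimes e_\theta+uw\,e_\theta\otimes Z .$$

So on $|y|<D$, the variation of the stress is bounded by $Ce^{-c|y|}(|\psi|+|\nabla\psi|+|Z|)$, with $Z$ formed from $\hat W$. By (7), the region $|y|>D$ contributes $\epsilon\,O(R^{-\infty})n(\hat W)$. Cauchy–Schwarz finishes the proof. ∎

We shall use repeatedly that, by (6),

$$\int\partial_iu\,\nu_j\,dy=\delta_{ij}+o(1).\tag{20}$$

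### 6.3 Bending modes: $2\le\ell\le k_0R$

Put $k=\ell/R$. The small constant $k_0$ is fixed at the end of this subsection, and the constants before that point do not depend on it.

**The deformation.** Take $f$ as in (15). Let $O_t(\theta)$ be the smallest rotation taking $e_\theta$ to the unit tangent of $R\Gamma_{t/R}$. At $t=0$, for $n=1,2$,

$$|\partial_t^nO|\le Ck^n,\qquad|R^{-1}\partial_\theta\partial_t^nO|\le Ck^{n+1}.\tag{21}$$

Identify $y$ with $y_1e_r+y_2e_z$, and define

$$X=\chi(4|y|/R)\,f+\chi(2k|y|)\,\dot Oy,\qquad Y=\chi(4|y|/R)\,\tilde f/R+\chi(2k|y|)\,\ddot Oy .$$

These fields are supported in $|y|\le R/2$, and $|\nabla X|\le Ck$, $|\nabla Y|\le Ck^2$. On $|y|\le1/(2k)$ we have, modulo $O(t^3)$,

$$\Phi_t=R\Gamma_{t/R}+O_ty,\qquad d\Phi_t=O_t+r^{-1}\big((\partial_\theta O_t)y\big)\otimes e_\theta.\tag{22}$$

Since $O_t$ is orthogonal, it follows that everywhere

$$|\dot{\mathfrak g}|\le Ck\min(1,k|y|),\qquad|\ddot{\mathfrak g}|\le Ck^2\min(1,k|y|).$$

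Each term in the density of $\Lambda$ is $O(e^{-c|y|}+|\nabla h|^2)$. So (8) and Lemma 8 give

$$|\ddot\Lambda|\le CR\big(k^3+L^{-2}k^2\log\ell\big),\qquad|\dot\Lambda'[\hat W]|\le Ck^2\sqrt R\,[\![\hat W]\!].\tag{23}$$

**The inductance.** We claim that, for small $k_0$,

$$-\ddot{\mathcal N}\ge cRk^2\,\frac{\log\ell}L-CR\Big(\frac{k^{5/2}}L+k^3\Big).\tag{24}$$

We have $4\pi\mathcal N_t=\iint|J(x)||J(x')|K_t\,dx\,dx'$, where

$$K_t=\frac{(d\Phi_te_\theta)(x)\cdot(d\Phi_te_\theta)(x')}{|\Phi_t(x)-\Phi_t(x')|}.$$

Everywhere $|\ddot K|\le Ck^2/|x-x'|$. By (3) and (8), pairs with $|y|$ or $|y'|$ larger than $1/(2k)$ contribute $O(Rk^2e^{-c/k})$.

For the other pairs, let $K_t^0$ be the kernel with $y=y'=0$ and the same two angles. Let $d$ be the distance between the corresponding points of the circle, and put $\rho=1+|y|+|y'|$. Then $|x-x'|\ge d/2$ and $k\rho\le C$.

*Case $d\le k^{-1/2}$.* The kernel is unchanged if we apply $O_t(\theta)^{-1}$ to all vectors in it. Join $x$ to $x'$ by the shorter path that is linear in the coordinates $(\theta,y)$. Its length is at most $C|x-x'|$. Along it, by (21) and (22), the $n$-th $t$-derivative of $O_t(\theta)^{-1}d\Phi_t$ is $O(k^{n+1}(d+\rho))$. Integrating along the path gives

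$$|\ddot K|\le Ck^3\Big(1+\frac\rho{|x-x'|}\Big),\qquad|\ddot K^0|\le Ck^3 .$$

*Case $d\ge k^{-1/2}$.* For $n=0,1,2$, the $n$-th $t$-derivative of the chord in $K_t^0$ is $O(k^nd)$. That of the difference between the chords in $K_t$ and $K_t^0$ is $O(k^n\rho)$. The two numerators agree at $t=0$, and their $n$-th derivatives differ by $O(k^{n+1}\rho)$. Hence

$$|\ddot K-\ddot K^0|\le C\rho k^2\big(d^{-2}+k/d\big).$$

Integrating these bounds with (3) and (8) shows that replacing $K$ by $K^0$ costs $O\big(RL^{-1}(k^{5/2}+k^3L)\big)$.

By Lemma 5 and scaling, the contribution of $K^0$ to $\ddot{\mathcal N}$ is

$$-\frac{\bar I^2}{2R}(\alpha_1^2n_1+\alpha_2^2n_2),\qquad\bar I=\int_{|y|\le1/(2k)}|J|\,\frac rR\,dy .$$

By (8), $\bar I\ge cL^{-1/2}$ when $k_0$ is small. This proves (24).

**Positivity.** For large $N$ we have $k\le3k_0(\log\ell)/L$. Indeed, for $\ell\ge\sqrt R$ this follows from $k\le k_0$, and otherwise from $k\le R^{-1/2}$.

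Insert (23) and (24) into (19), and absorb the cross term by Young's inequality. For every $W$ as in Lemma 8,

$$F''[W_X+W]\ge\big(c-Ck_0^{1/2}-o(1)\big)\,Rk^2\,\frac{\log\ell}L .$$

We now fix $k_0$ so small that the right side is positive for large $N$.

The vector $\dot Oy$ is parallel to $e_\theta$. By (20), the $\xi$-component of $W_X$ therefore has $P\xi=-(\mathrm{Id}+o(1))(f_r,f_z)$, with a matrix independent of $\theta$. Multiples of (15) realize every pair $(f_r,f_z)$ of mode $\ell$.

Consequently, an element of $\Sigma$ of mode $\ell$ either has $P\xi=0$, or is a nonzero multiple of some $W_X+W$ up to a gauge direction. Lemma 7 covers the first case, and also all $\ell\ge k_0R$. Thus $F''$ is strictly positive on every mode $\ell\ge2$ of $\Sigma$.

### 6.4 Mode one

Up to sign, the horizontal translations have $\xi$-components $\partial_ru$ times $\cos\theta$ or $\sin\theta$. The two rotations have $(z\partial_r-r\partial_z)u$ times $\cos\theta$ or $\sin\theta$.

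By (6) and (20), their four images under $P$ form a basis of the $\mathbb R^2$-valued functions of mode one. Subtracting these null vectors, we may assume $P\xi=0$, and Lemma 7 applies.

### 6.5 Mode zero

The reflection in Step 5 of Proposition 4 splits mode zero into two $F''$-orthogonal parts. The odd part has components $(a_\theta,\zeta,b_r,b_z)$. The even part has components $(\eta,a_r,a_z,\xi,b_\theta)$.

*Odd part.* By (16) and (17),

$$F''[W]\ge\int|\operatorname{curl}a|^2+|\phi|^2|a|^2+|Z|^2+g^{-2}|\nabla b|^2 .$$

This holds first for $\zeta$ compactly supported off the axis, and then in general by density and Fatou's lemma. The right side vanishes only if $a=b=0$ and $\zeta$ is a multiple of $u$. That is the phase generator.

*Even part.* Take $X=\chi(4|y|/R)e_r$ and $Y=0$. By (20), subtracting multiples of $W_X$ and of the vertical translation achieves $P\xi=0$. It therefore suffices to show that (19) is positive for this $X$ and every even $W$ as in Lemma 8.

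On $|y|\le R/4$ we have $\mathfrak g_t=dr^2+dz^2+(r+t)^2d\theta^2$. Thus the density of $\Lambda_t$ there is

$$\Big(1+\frac tr\Big)\Big(e_0-\tfrac12h^2u^2-\tfrac1{2g^2}|\nabla h|^2\Big)+\Big(1+\frac tr\Big)^{-1}\tfrac12u^2w^2,$$

where $e_0$ is the density of $\mathcal E_0$. On $R/4\le|y|\le R/2$ we have $|\dot{\mathfrak g}|^2+|\ddot{\mathfrak g}|\le CR^{-2}$. From (7)–(9) we get $|\ddot\Lambda|\le C/(LR)$.

The contribution of $e_0$ to $\dot\Lambda'[\hat W]$ is $\mathcal E_0'(\Psi)[\chi_D\psi/r]+O(R^{-3/2})[\![\hat W]\!]$. The field equations give $\mathcal E_0'(\Psi)[\psi]=\int(h^2-w^2)u\xi$. This term and all the remaining ones in $|y|<D$ thus contain a factor $uw$ or $uh$. Hence, by (7) and (9),

$$|\dot\Lambda'[\hat W]|\le C(LR)^{-1/2}[\![\hat W]\!].$$

Next we estimate $\mathcal N_t$. Up to errors $O(R^{-\infty})$ in its derivatives, we may restrict to $|y|,|y'|\le D$. Integrating over the angles gives

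$$\mathcal N_t=\iint|J(y)||J(y')|\,\varpi\,M\Big(\frac{|y-y'|}\varpi\Big)\,dy\,dy',\qquad\varpi=\sqrt{(r+t)(r'+t)},$$

$$M(v)=\frac12\int_0^{2\pi}\frac{\cos x\,dx}{\sqrt{v^2+4\sin^2(x/2)}} .$$

For small $v$, we have $M=\log(1/v)+O(1)$, and $vM'$, $v^2M''$ are bounded. The first two $\varpi$-derivatives of $\varpi M(|y-y'|/\varpi)$ are $M-vM'$ and $v^2M''/\varpi$. Also $\dot\varpi=1+O(D^2/R^2)$ and $\ddot\varpi=O(D^2/R^3)$. Therefore

$$\dot{\mathcal N}=(1+o(1))I^2L\ge c,\qquad|\ddot{\mathcal N}|\le C/(LR).$$

For $\hat W$ we have $Z=-u(b+\tilde b)$. So (18), (8) and $-\Delta B=g^2J$ give

$$c\le g^2\dot{\mathcal N}=\int J\cdot(b+\tilde b)-g^{-2}\int\nabla B\cdot\nabla b\le C\sqrt R\,\big([\![\hat W]\!]+\|\nabla b\|\big).$$

Thus $[\![\hat W]\!]^2+\|\nabla b\|^2\ge c/R$. Now (19) and Young's inequality yield

$$F''[W_X+W]\ge\frac cR-\frac C{LR}>0 .$$

This completes the proof of Proposition 6. ∎

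## 7. Proof of Theorem 1

Let $U_N=(\phi_N,A_N,\sigma_N,B_N)$ be the critical point of Proposition 4, and let $\mathbf X_N$ be the associated state.

**Part 1.** The planar field $\phi_0$ has a single zero, which is nondegenerate and of degree one. By (6), the same is true of $\phi_N$ in the $(r,z)$ half-plane. So its zero set in $\mathbb R^3$ is one circle, of radius $R+o(1)$. Finally $H=F+\omega Q$ and $\omega Q=2\mathcal K=O(R/L)$, which gives the energy.

**Part 2.** If $\omega=0$, then $h=0$ and the solution is static. Otherwise $\omega Q=2\mathcal K>0$. The momentum density

$$-\langle\pi_\sigma,\nabla_B\sigma\rangle+g^{-2}E_B\times\operatorname{curl}B$$

is axisymmetric, so the angular momentum is vertical. Using $\Delta h=g^2u^2h$, its value is

$$\int hu^2(N-rB_\theta)-g^{-2}\int\nabla h\cdot\nabla(rB_\theta)=N\int hu^2=NQ .$$

**Part 3.** Fix $N$. By Sections 6.4 and 6.5, the $\sigma$-components of the six generators are linearly independent. Choose $s_1,\dots,s_6\in C_c^\infty$ dual to them, and let

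$$\Sigma_0=\Big\{W\in\Sigma:\int\langle s,s_j\rangle=0\ \text{ for all }j\Big\}.$$

By Proposition 6, $F''$ is strictly positive on $\Sigma_0$.

It is also coercive there. By (16), (7) and $|\omega|<m$, on $\Sigma$ it dominates the sum of a coercive form and a weakly continuous form. Suppose that unit vectors $W_n\in\Sigma_0$ satisfy $F''[W_n]\to0$. A nonnegative bounded quadratic form is weakly lower semicontinuous, so every weak limit of $W_n$ is zero. The weakly continuous part then tends to zero, which is a contradiction.

Now let $\mathbf X$ be close to $\mathbf X_N$. By the implicit function theorem, a small rigid motion and phase rotation arrange that $\int\langle\sigma-\sigma_N,s_j\rangle=0$ for all $j$. A second application gives a small $q\in H^2$ with

$$\operatorname{div}(A+\nabla q-A_N)=\langle i\phi_N,e^{iq}\phi\rangle ,$$

because the linearization in $q$ is the invertible operator $\Delta-|\phi_N|^2$.

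The transformed state is still close to $\mathbf X_N$, and now $U-U_N\in\Sigma_0$. Taylor's formula gives

$$F(U)-F(U_N)\ge c_N\|U-U_N\|_{\mathcal H}^2 .$$

The map $\sigma\mapsto(h_\sigma\sigma,\nabla h_\sigma)$ is locally Lipschitz from $H^1$ to $L^2$. So (1) controls $\|\Pi-\Pi_N\|^2$ as well. Since $H$, $Q$ and $d$ are $\mathcal G$-invariant, Part 3 follows.

**Part 4.** The function $\min(d,1)$ is Lipschitz on bounded sets of states. Indeed, if $\|\gamma\mathbf X-\mathbf X_N\|\le1$, the gauge function $q$ of $\gamma$ has $\|\nabla q\|_{H^1}$ bounded in terms of $\|A\|_{H^1}$. This bounds the Lipschitz constant of $\gamma$. So $\min(d(\mathbf X(t)),1)$ is continuous in $t$.

Let $\epsilon<\min(\delta_N,1)$. If $d(\mathbf X(0))$ is small enough, continuity and invariance of $H-\omega Q$ give

$$(H-\omega Q)(\mathbf X(0))<(H-\omega Q)(\mathbf X_N)+c_N\epsilon^2 .$$

The left side is conserved. By Part 3, $d(\mathbf X(t))$ can never equal $\epsilon$, so it remains smaller than $\epsilon$. ∎
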